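\documentclass[11pt]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage{hyperref}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\SBim}{SBim}
\DeclareMathOperator{\FT}{FT}
\DeclareMathOperator{\HT}{HT}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\tr}{tr}
\newcommand{\one}{\mathbf{1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bm}{\mathbf{m}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
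\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\title{Categorified Young symmetrizers and the diagonalization of full twists in all finite types}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent For a finite Coxeter group $W$ with degrees $d_1,\dots,d_n$, the Young symmetrizer is categorified by a complex of Soergel bimodules $\bP_W$. Its endomorphism ring has been computed in types $\mathbb{A}$ and $\mathbb{B}$ by recursions built from two eigenmaps. We prove that for every $W$ the $dg$-algebra $\End(\bP_W)$ is formal, and that its cohomology is a polynomial ring on generators of degrees $qt^{1-d_i}$. The same construction produces eigenmaps for the full twist, and we use it to settle a conjecture of Elias and Hogancamp: the full twist is categorically diagonalizable if and only if $W$ has no factor of type $\mathbb{E}_7$, $\mathbb{E}_8$, $\mathbb{H}_3$ or $\mathbb{H}_4$. In particular it is diagonalizable in types $\mathbb{B}$ and $\mathbb{D}$.
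\end{abstract}

\section{Introduction}

In type $\mathbb{A}$, Hogancamp~\cite{Hog18} constructed the categorified Young symmetrizer $\bP_W$ and showed that its endomorphisms form a polynomial ring. It is one of a family of idempotents $\bP_\lambda$, indexed by two-sided cells, with which Elias and Hogancamp~\cite{EH2} diagonalized the full twist $\FT$. They conjectured that $\FT$ is categorically diagonalizable for every finite Coxeter group. The main difficulty is to find, for each cell $\lambda$, a chain map
\[\alpha_\lambda: q^{\ba(\lambda)}t^{\ba(w_0\lambda)}\one\longrightarrow \FT\]
that acts invertibly on $\lambda$ modulo lower cells. Here $\ba$ is Lusztig's function. Elias and Jensen~\cite{EJ} treated type $\mathbb{C}_2$, including a version in positive characteristic. We know of no earlier proof or disproof for an irreducible group of rank at least three outside type $\mathbb{A}$.

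\c{C}ataltepe~\cite{Cat} recently extended the description of $\bP_W$ to type $\mathbb{B}$, with diagonalization in that type as the stated aim. A Jucys--Murphy complex with two eigenmaps leads there from $\bP_{\mathbb{B}_n}$ to $\bP_{\mathbb{B}_{n+1}}$, and it follows that $H^\bullet\End(\bP_{\mathbb{B}_n})$ is a polynomial ring. The recursion depends on features special to the tower $\mathbb{B}_1\subset\mathbb{B}_2\subset\cdots$.

We treat all finite types at once, without a recursion. Theorem~\ref{thm:ring} gives a quasi-isomorphism of $dg$-algebras
\[\End(\bP_W)\simeq\R[u_1,\dots,u_n],\qquad \deg(u_i)=qt^{1-d_i}.\]
Theorem~\ref{thm:eigenmaps} shows that $\alpha_\lambda$ exists exactly when the cell $\lambda$ is not exceptional. Theorem~\ref{thm:diag} deduces that the conjecture of Elias and Hogancamp is true in types $\mathbb{A}$, $\mathbb{B}$, $\mathbb{D}$, $\mathbb{E}_6$, $\mathbb{F}_4$ and $\mathbb{I}_2(m)$, and false in types $\mathbb{E}_7$, $\mathbb{E}_8$, $\mathbb{H}_3$ and $\mathbb{H}_4$.

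The positive results come from one complex $\bZ$, an extension of $|W|$ Rouquier complexes on which two sets of polynomial variables act. It turns every diagonally alternating polynomial into a map $\one\to\FT$. In type $\mathbb{A}$, the relation between such maps and alternating polynomials is due to Gorsky and Hogancamp~\cite{GH}, whose $y$-ification we use; see also~\cite[\S7]{EH2}. The complex $\bZ$ is modeled on the Harish-Chandra transform of the Springer sheaf, as studied in~\cite{BT}, and on the derived trace of~\cite{GHW}. In the picture of~\cite{GNR} it plays the part of the dual Procesi bundle. Our proofs are algebraic and do not use these interpretations.

\section{Preliminaries}

Let $(W,S)$ be a finite Coxeter system of rank $n$, with longest element $w_0$ of length $N$. Let $R=\R[x_1,\dots,x_n]$ be the ring of functions on its geometric representation, in orthonormal coordinates, and let $\mathbb{F}$ be the fraction field of $R$. We write $\SBim$ for the category of Soergel bimodules, $\Ch^-$ for bounded above complexes, and $\K^b$, $\K^-$ for homotopy categories. Our general reference is~\cite{EMTW}.

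\subsection{Gradings and resolutions}

As in~\cite{Cat}, $Q$ raises the bimodule degree, $T$ raises the cohomological degree, and
\[q=Q^2,\qquad t=T^2Q^{-2}.\]
Thus $\deg(x_i)=q$. The complex $\Hom(X,Y)$ is bigraded, and a closed element of degree $\Sigma$ is a chain map $\Sigma X\to Y$. Tensor products are written by juxtaposition, so $fX$ means $f\otimes\id_X$.

The category $\SBim$ is pivotal, with $B_w^\vee=B_{w^{-1}}$. By~\cite{EW}, $B_w$ categorifies the Kazhdan--Lusztig element $b_w$, with $Q^{-1}$ acting as $v$. The space $\Hom(B_u,B_w)$ is free of finite rank over $R$ on either side. It lies in degrees $\geq0$, and its degree zero part is $\delta_{uw}\R$. The graded rank of $\Hom(\one,B_w)$ and of $\Hom(B_w,\one)$ is the Kazhdan--Lusztig polynomial $h_{e,w}(Q)$.

By a \textbf{module} we mean a graded contravariant linear functor from $\SBim$ to vector spaces. Equivalently, it is a graded module over the Noetherian algebra $\bigoplus_{u,w}\Hom(B_u,B_w)$. Soergel bimodules are the finitely generated projective modules. A \textbf{resolution} is a complex $X$ in cohomological degrees $\leq0$ such that every $\Hom(B_w,X)$ has cohomology only in degree zero. If $X$ and $Y$ are resolutions, then $\Hom(X,Y)$ has no negative cohomology, and its $H^0$ consists of the maps between the modules they resolve. A bounded above complex $X$ is contractible if every $\Hom(B_w,X)$ is acyclic.

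\subsection{Rouquier complexes}

Let $F(s)=(B_s\to t^{1/2}\one)$, and let $F(b)$ be the Rouquier complex of a braid $b$. Write $\Delta_w$ for the minimal complex of the positive lift of $w$, and $\nabla_w$ for the minimal complex of $\Delta_{w^{-1}}^{-1}$. Put
\[\HT=\Delta_{w_0},\qquad \FT=\Delta_{w_0}\Delta_{w_0},\qquad \FT^{-1}=\nabla_{w_0}\nabla_{w_0}.\]
We use the following facts.
\begin{enumerate}[label=(R\arabic*)]
\item The degree $j$ term of $\Delta_w$ is a sum of bimodules $Q^{-j}B_u$. It is $B_w$ for $j=0$, and otherwise involves only $u<w$ \cite[Theorem 6.9]{EW}. The contravariant monoidal duality that fixes each $B_u$ and inverts shifts takes $\Delta_w$ to $\nabla_w$.
\item $H^\bullet\Hom(\Delta_u,\nabla_w)$ is zero for $u\neq w$. For $u=w$ it is free of rank one over $R$, generated by a degree zero map that is the identity on $B_w$ \cite{LW}.
\item On $\Delta_w$ and $\nabla_w$, right multiplication by $f\in R$ is homotopic to left multiplication by $w(f)$. Moreover $\Delta_sB_z\simeq QB_z$ if $sz<z$, and likewise on the right.
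\end{enumerate}

\begin{lemma}\label{lem:costandard}
The complex $\nabla_u\nabla_w$ is a resolution, and $H^0\Hom(B,\nabla_u\nabla_w)$ is free over $R$ for all $B\in\SBim$.
\end{lemma}
\begin{proof}
We have $\Hom(B,\nabla_u\nabla_w)\simeq\Hom(B\Delta_{w^{-1}},\nabla_u)$. If $sz>z$, then $B_s\Delta_z\simeq Q^{-1}B_s\Delta_{sz}$ is an extension of $\Delta_{sz}$ and $Q^{-1}\Delta_z$. So for a Bott--Samelson bimodule $B$, the complex $B\Delta_{w^{-1}}$ is an iterated extension of complexes $Q^k\Delta_z$. Now apply (R2).
\end{proof}

Let $\SBim\otimes_R\SBim$ be the additive category generated by symbols $X\boxtimes Y$, with morphism spaces $\Hom(X,X')\otimes_R\Hom(Y,Y')$. For $i=(u,w)$ put $\Delta_i=\Delta_u\boxtimes\Delta_w$ and $\nabla_i=\nabla_u\boxtimes\nabla_w$. By the K\"unneth formula, (R2) holds for these objects too.

\begin{lemma}\label{lem:filtration}
Let $X$ be a bounded above complex over $\SBim$ or over $\SBim\otimes_R\SBim$. Suppose each $M_i=H^\bullet\Hom(\Delta_i,X)$ is finitely generated over $R$. Then $X$ is homotopy equivalent to a finite iterated extension of shifts of the $\nabla_i$. If the $M_i$ are free, the shifts of $\nabla_i$ that occur are the degrees of a basis of $M_i$.
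\end{lemma}
\begin{proof}
Refine the Bruhat order to a total order, and take the least $i$ with $M_i\neq0$. The cone of $\Delta_i\to\nabla_i$ is built from the $\Delta_j$ with $j<i$, so $M_i=H^\bullet\Hom(\nabla_i,X)$. A minimal generating set of $M_i$ therefore gives a map from a sum of shifts of $\nabla_i$ to $X$. By (R2), passing to its cone replaces $M_i$ by a shift of its first syzygy and leaves the other $M_j$ unchanged. By Hilbert's syzygy theorem, all the $M_j$ vanish after finitely many steps. The remaining complex is contractible, since the $\Delta_j$ generate $\K^b$.
\end{proof}

\subsection{Two-sided cells}

Two-sided cells are ordered so that $\{w_0\}$ is lowest. The map $\lambda\mapsto w_0\lambda$ reverses this order, and each cell is closed under inversion. Put
\[\ba'(\lambda)=\ba(w_0\lambda),\qquad \Sigma_\lambda=q^{\ba(\lambda)}t^{\ba'(\lambda)}.\]
When $\lambda$ is fixed we write $a=\ba(\lambda)$ and $a'=\ba'(\lambda)$. We also write $\Sigma_\lambda$ for the object $\Sigma_\lambda\one$.

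Let $\cS_\lambda$ be the quotient of $\SBim$ by the morphisms that factor through sums of shifts of $B_u$ with $u\not\geq\lambda$. It is a monoidal Krull--Schmidt category whose indecomposables are the shifts of the $B_u$ with $u\geq\lambda$.

Lusztig's properties P1--P15 hold for $W$ by~\cite[\S15]{Lus03} and~\cite{EW}. They give the first three facts below. The fourth is a theorem of Mathas~\cite{Mat}; see also~\cite[Theorem 2.3]{Lus15}.
\begin{enumerate}[label=(C\arabic*)]
\item If $\mu<\lambda$, then $\ba(\mu)>\ba(\lambda)$ and $\ba'(\mu)<\ba'(\lambda)$.
\item $h_{e,u}\in v^{\ba(u)}\mathbb{Z}[v]$.
\item If $Q^kB_u$ is a summand of $B_wB_z$, then $|k|\leq\ba(u)$. Equality forces $u$, $w$ and $z$ to lie in one cell.
\item There is an involution $z\mapsto z^*$ of $\lambda$ such that $[\HT]\,b_z\equiv\pm v^{a'-a}b_{z^*}$ modulo lower cells.
\end{enumerate}

Let $C_z\in\R W$ be the image of $b_z$ under the homomorphism $v\mapsto1$, $b_s\mapsto1-s$. An irreducible representation $E$ of $W$ \textbf{belongs to} $\lambda$ if it occurs in the subquotient of $\R W$ spanned by the $C_z$ with $z\in\lambda$. Each $E$ belongs to exactly one cell $\lambda$, and then $C_zE\neq0$ for some $z\in\lambda$. We use the following part of the classification of special representations; see~\cite[Chapters 4, 5]{Lus84} and~\cite[\S6.5 and Appendix C]{GP}.
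\begin{enumerate}[label=(C5)]
\item Exactly one representation $E_\lambda$ belonging to $\lambda$ occurs among the polynomials of degree $\ba(\lambda)$. It satisfies $E_\lambda\otimes\sgn\cong E_{w_0\lambda}$ unless $\lambda$ is \textbf{exceptional}. A cell of a product is exceptional when one of its factors is. The exceptional cells of the irreducible groups are these:
\[\begin{array}{c|cccc}
W&\mathbb{H}_3&\mathbb{H}_4&\mathbb{E}_7&\mathbb{E}_8\\\hline
\dim E_\lambda&4&16&512&4096\\
(a,a')&(3,3)&(3,18),\ (18,3)&(11,11)&(11,26),\ (26,11)\\
N&15&60&63&120
\end{array}\]
\end{enumerate}

\subsection{Idempotents and diagonalizations}

\begin{thm}[\cite{Hog20}]\label{thm:P}
Up to homotopy equivalence there is a unique $\bP_W\in\Ch^-(\SBim)$ with a map $\eta:\one\to\bP_W$ such that $B_s\bP_W\simeq0\simeq\bP_WB_s$ for all $s\in S$, and $\Cone(\eta)$ is equivalent to a complex in which no shift of $\one$ is a summand.
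\end{thm}

\begin{definition}[\cite{EH1}]
A \textbf{scalar object} is a finite sum of shifts of $\one$. A \textbf{diagonalization} of $\FT$ consists of finitely many maps $\alpha_i:\Sigma_i\to\FT$ from scalar objects, and nonzero complexes $\bP_i\in\K^-(\SBim)$, such that:
\begin{itemize}
\item $\bP_i\bP_i\simeq\bP_i$, and $\bP_i\bP_j\simeq0$ for $i\neq j$;
\item $\one$ is homotopy equivalent to a one-sided twist of $\bigoplus_i\bP_i$;
\item $\Cone(\alpha_i)\bP_i\simeq0\simeq\bP_i\Cone(\alpha_i)$.
\end{itemize}
\end{definition}

\begin{definition}[\cite{EH2}]
A chain map $\alpha:\Sigma_\lambda\to\FT$ is a \textbf{$\lambda$-equivalence} if $\alpha B_z$ is invertible in $\K^b(\cS_\lambda)$ for all $z\in\lambda$. Equivalently, the minimal complex of $\Cone(\alpha)B_z$ involves only cells below $\lambda$.
\end{definition}

\subsection{$y$-ifications}

Let $\zeta_1,\dots,\zeta_m$ be endomorphisms of the identity functor of degree $q$, and let $y_1,\dots,y_m$ be variables of degree $t$. Following~\cite{GH}, a \textbf{$y$-ification} of a complex $X$ is a power series $\delta=\sum_I\delta_Iy^I\in\End(X)[[y]]$ of degree $T$ with
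\[\delta_0=d_X,\qquad \delta^2=\sum_i\zeta_iy_i.\]
This is a system of higher homotopies in the sense of Shamash and Eisenbud~\cite{Sha,Eis}. For $y$-ified complexes $X$ and $Y$, the homogeneous elements of $\Hom(X,Y)[[y]]$ span a complex $\Hom_y(X,Y)$ with differential $[\delta,-]$.

\begin{lemma}\label{lem:yify}
A resolution of a module killed by the $\zeta_i$ has a $y$-ification. Every degree zero chain map between $y$-ified resolutions is the constant term of a closed degree zero element of $\Hom_y$.
\end{lemma}
\begin{proof}
Solve for the coefficients by induction on $|I|$. The terms $\delta_I$ with $|I|=1$ exist because each $\zeta_i$ is null-homotopic. The obstruction to $\delta_I$ for $|I|\geq2$ is a cohomology class of degree $2-2|I|$. The obstruction to the $I$-th coefficient of a map, for $|I|\geq1$, has degree $1-2|I|$. These degrees are negative, so the classes vanish.
\end{proof}

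On $\SBim$ we take $\zeta_i$ to be left multiplication by $x_i$ minus right multiplication by $x_i$. We give $\one$ the $y$-ification $\delta=0$, so that $\End_y(\one)=\R[x,y]$. By Lemma~\ref{lem:costandard} and (R3), $\FT^{-1}$ has a $y$-ification, which we fix. The group $W$ acts on the $y_i$ by the same matrices as on the $x_i$, and we put $\Alt=\sum_w\sgn(w)\,w$.

\section{Eigenmaps for the full twist}

We first state the results. The key step is the following lifting property.

\begin{proposition}\label{prop:alt}
There is a closed degree zero element $\Psi\in\Hom_y(\one,\FT^{-1})$ with the following property. For every bihomogeneous alternating polynomial $G\in\R[x,y]$, there is a closed element $\beta\in\Hom_y(\FT^{-1},\one)$ of the same degree as $G$ with $\beta\circ\Psi=G$.
\end{proposition}

We apply it to the alternating polynomial that pairs $E_\lambda$ with $E_{w_0\lambda}$. This gives one direction of the next theorem. The other direction is proved in Section~\ref{sec:exceptional}.

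\begin{thm}\label{thm:eigenmaps}
A two-sided cell $\lambda$ admits a $\lambda$-equivalence if and only if it is not exceptional.
\end{thm}

\begin{thm}\label{thm:diag}
The following are equivalent.
\begin{enumerate}[label=(\arabic*)]
\item $W$ has no irreducible factor of type $\mathbb{E}_7$, $\mathbb{E}_8$, $\mathbb{H}_3$ or $\mathbb{H}_4$.
\item $\FT$ has a diagonalization.
\item There are finitely many maps $\alpha_i$ from scalar objects to $\FT$ with $\bigotimes_i\Cone(\alpha_i)\simeq0$.
\end{enumerate}
When these hold, there is a diagonalization $(\bP_\lambda,\alpha_\lambda)$ indexed by the two-sided cells, in which $\alpha_\lambda$ is a $\lambda$-equivalence and $\bP_{\{e\}}=\bP_W$. The product $\bigotimes_\lambda\Cone(\alpha_\lambda)$ is contractible in every order, and no factor can be omitted.
\end{thm}

\subsection{The half twist on a cell}

Parts (2) and (3) of the next proposition were conjectured in~\cite{EH2} and proved there in type $\mathbb{A}$. For Weyl groups, closely related statements about category $\mathcal{O}$ and Harish-Chandra bimodules appear in~\cite{Maz} and~\cite[Proposition 4.1]{BFO}.

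\begin{proposition}\label{prop:half}
Let $z\in\lambda$.
\begin{enumerate}[label=(\arabic*)]
\item The terms of $\HT$ in cohomological degrees $<a'$ vanish in $\cS_\lambda$. So do the terms of $\FT^{-1}$ in degrees $>-2a'$.
\item In $\K^b(\cS_\lambda)$ we have $\HT B_z\simeq q^{a/2}t^{a'/2}B_{z^*}$, and hence $\FT B_z\simeq\Sigma_\lambda B_z$.
\item Over $\SBim$, all other summands of the minimal complex of $\HT B_z$ lie in cohomological degrees $<a'$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) By (R1) and the Kazhdan--Lusztig inversion formula, the multiplicity of $Q^{-j}B_u$ in the degree $j$ term of $\HT$ is the coefficient of $v^j$ in $h_{e,w_0u}$. If it is nonzero and $u\geq\lambda$, then $j\geq\ba'(u)\geq a'$ by (C2) and (C1). Dually, the terms of $\nabla_{w_0}$ in degrees $>-a'$ vanish in $\cS_\lambda$.

(2) Let $Y_z$ be the minimal complex of $\HT B_z$ over $\cS_\lambda$. By (1) and (C3), a summand in degree $j$ has the form $Q^{k-j}B_u$ with $u\in\lambda$, $j\geq a'$ and $k\leq a$. By (C4), $Q^{a-a'}B_{z^*}$ occurs, and the inequalities force it to lie in degree $a'$.

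Suppose the top degree $m$ of $Y_z$ exceeds $a'$, and let a shift of $B_u$ occur there. Project $Y_{u^*}$ onto the copy of $B_u$ in its bottom degree, and include this in the top degree of $Y_z$. The result is a chain map of cohomological degree $m-a'>0$. It is not null-homotopic, because the differentials of minimal complexes lie in the radical. But $\HT$ is invertible, so $H^\bullet\Hom(Y_{u^*},Y_z)\cong\Hom(B_{u^*},B_z)$ lies in cohomological degree zero. This is a contradiction. Hence $Y_z$ is concentrated in degree $a'$, and (C4) identifies it.

(3) We use induction on $\lambda$. Suppose a summand $Q^kB_u$ with $u<\lambda$ occurs in a degree $m\geq a'$, and take $m$ maximal. By (2), $m$ is the top degree. The inclusion of this summand gives a nonzero map $T^mQ^k\nabla_{w_0}B_u\to B_z$. By induction and duality, $\nabla_{w_0}B_u$ is equivalent to a complex in degrees $\geq-\ba'(u)$. So $m\leq\ba'(u)<a'$, a contradiction.
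\end{proof}

\subsection{Conjugation by braids}\label{ssec:conj}

Let $H_\lambda$ be the space of homotopy classes of chain maps $\Sigma_\lambda\to\FT$. The space $H_{\{e\}}$ is spanned by the inclusion of the last term $t^N\one$.

As in~\cite[\S2.9]{EH2}, braids act on these spaces by conjugation. For a braid $b$, choose an equivalence $c_b:F(b)\FT\to\FT F(b)$, and define $b\cdot\alpha$ by
\[(b\cdot\alpha)F(b)=c_b\circ(F(b)\alpha).\]
Rouquier complexes are invertible, so $c_b$ is unique up to a scalar. We normalize it so that $b$ acts trivially on $H_{\{e\}}$. This gives an action of the braid group on every $H_\lambda$.

For $z\in\lambda$ and $\alpha\in H_\lambda$, Proposition~\ref{prop:half}(2) shows that $\alpha B_z$ is either zero or invertible in $\K^b(\cS_\lambda)$. Let $H^\circ_z\subset H_\lambda$ be the subspace where it is zero. It has codimension at most one.

\begin{lemma}\label{lem:conj}
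The subspace $H^\circ_z$ is stable under the braid group and independent of $z\in\lambda$. If $sz>z$, then $s$ acts trivially on $H_\lambda/H^\circ_z$.
\end{lemma}
\begin{proof}
Let $\kappa:t^{1/2}\one\to\Delta_s$ be the inclusion of the last term. It spans the homotopy classes of its degree. Hence $c_s\circ(\kappa\FT)=r\,(\FT\kappa)$ for a scalar $r$, and so $(s\cdot\alpha)\otimes\kappa=r\,\alpha\otimes\kappa$ for all $\alpha$ in any $H_\mu$. Taking $\alpha$ to span $H_{\{e\}}$ shows that $r=1$. Thus
\begin{equation}\label{eq:kappa}
(s\cdot\alpha-\alpha)\otimes\kappa=0.
\end{equation}

Suppose $sz>z$. Then no shift of $B_z$ is a summand of $B_sB_z$, so $\kappa B_z\neq0$ in $\K^b(\cS_\lambda)$. By~\eqref{eq:kappa}, $(s\cdot\alpha-\alpha)B_z$ cannot be invertible, so $s\cdot\alpha-\alpha\in H_z^\circ$.

Suppose $sz<z$. The map $\alpha B_z$ is invertible if and only if $(s\cdot\alpha)\Delta_sB_z$ is. By (R3), this holds if and only if $(s\cdot\alpha)B_z$ is invertible. In both cases $s$ preserves $H^\circ_z$.

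Now let $\alpha\notin H^\circ_z$. Then $b^{-1}\cdot\alpha\notin H^\circ_z$, so $\alpha F(b)B_z$ is invertible for every braid $b$. Rouquier complexes generate $\K^b(\SBim)$, so $\alpha XB_zX'$ is invertible for all $X,X'\in\SBim$. Every $B_{z'}$ with $z'\in\lambda$ is a summand of some $XB_zX'$. Therefore $\alpha\notin H^\circ_{z'}$.
\end{proof}

In particular, $\alpha$ is a $\lambda$-equivalence as soon as $\alpha B_z\neq0$ in $\K^b(\cS_\lambda)$ for a single $z\in\lambda$.

\subsection{The complex $\bZ$}

The category $\SBim_{W\times W}$ is generated by the objects $X\boxtimes Y$, now with morphism spaces tensored over $\R$. Write $x,x'$ for the left and right actions on $X$, and $x'',x'''$ for the left and right actions on $Y$. The functor $\bm(X\boxtimes Y)=XY$ identifies $x'$ with $x''$, so it factors through $\SBim\otimes_R\SBim$.

Consider the module $\mathcal{M}=\Hom(\bm(-),\one)$ over $\SBim_{W\times W}$. By (R2), applying it to $\Delta_u\boxtimes\Delta_w$ gives the cohomology
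\begin{equation}\label{eq:M}
H^\bullet\Hom(\Delta_u\Delta_w,\one)=\begin{cases}R&\text{if }w=u^{-1},\\0&\text{otherwise.}\end{cases}
\end{equation}
By Lemma~\ref{lem:filtration} for the group $W\times W$, the module $\mathcal{M}$ has a bounded resolution $\bD$. The augmentation of $\bD$ is a chain map $\ev:\bm(\bD)\to\one$. Every map $\bm(Y)\to\one$ with $Y\in\SBim_{W\times W}$ has the form $\ev\circ\bm(\varphi)$ for some $\varphi:Y\to\bD^0$.

The module $\mathcal{M}$ is killed by $x_i-x_i'''$ and by $x_i''-x_i'$. Lemma~\ref{lem:yify} therefore gives $\delta\in\End(\bD)[y,y']$, with constant term $d_{\bD}$, such that
\begin{equation}\label{eq:curv}
\delta^2=\sum_i(x_i-x_i''')\,y_i+\sum_i(x_i''-x_i')\,y_i'.
\end{equation}

\begin{definition}
Let $\R[y']^*$ be the graded dual of $\R[y']$. We define
\[\bZ=\bm(\bD)\otimes\R[y']^*\in\Ch^-(\SBim),\]
with differential $\bm(\delta)|_{y=0}$ and $y$-ification $\bm(\delta)$.
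\end{definition}

The ring $\R[x',y']$ acts on $\bZ$ by closed elements of $\End_y(\bZ)$. The complex $\bZ$ lies in degrees $\leq0$ and has $\bZ^0=\bm(\bD^0)$. So $\ev$ defines a closed element of $\Hom_y(\bZ,\one)$.

\begin{lemma}\label{lem:Z}
\leavevmode
\begin{enumerate}[label=(\arabic*)]
\item The complex $\bZ$ is an iterated extension of the complexes $\nabla_w\nabla_{w^{-1}}$, each occurring once. In particular it is a resolution, and $H^0\Hom(B,\bZ)$ is free over $R$ for all $B\in\SBim$.
\item The $\mathbb{F}[y]$-module $\mathbb{F}\otimes_RH^\bullet\Hom_y(\one,\bZ)$ has a basis $(j_w)_{w\in W}$ of cohomological degree zero such that
\[G(x',y')\,j_w=(wG)(x,y)\,j_w\]
for every polynomial $G$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The complex $\bZ$ is the image under $\bm$ of the complex $\overline{\bD}=\bD\otimes\R[y']^*$ over $\SBim\otimes_R\SBim$. For each object $Y$, the complex $\Hom(Y,\bD)$ is a free resolution of $\mathcal{M}(Y)$ over $\R[x',x'']$. The elements $x_i''-x_i'$ form a regular sequence, and $\delta|_{y=0}$ is a system of higher homotopies for them. By the theorem of Shamash and Eisenbud~\cite[Theorem 7.2]{Eis}, $\Hom(Y,\overline{\bD})$ is a resolution of $\mathcal{M}(Y)$ over the quotient ring.

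Thus $\overline{\bD}$ resolves $\mathcal{M}$ over $\SBim\otimes_R\SBim$. By~\eqref{eq:M} and Lemma~\ref{lem:filtration}, it is an iterated extension of the $\nabla_w\boxtimes\nabla_{w^{-1}}$. Apply $\bm$ and Lemma~\ref{lem:costandard}.

(2) Put $M=H^0\Hom(\one,\bZ)$. The complex $\Hom(\one,\bZ)$ lies in degrees $\leq0$ and has no other cohomology. So the projection $\Hom_y(\one,\bZ)\to M[y]$ is a quasi-isomorphism.

The extensions in (1) are compatible with $x'$. They filter $M$ with subquotients $H^0\Hom(\one,\nabla_w\nabla_{w^{-1}})=R$, on which $f(x')$ acts as $w(f)$, by (R2) and (R3). So $M$ has an $R$-basis of degree zero in which each $f(x')$ is triangular, with diagonal entries $w(f)$. These eigenvalues are distinct for generic $f$. Hence a unitriangular change of basis over $\mathbb{F}$ produces eigenvectors $j_w$.

Each $y_i'$ commutes with $x'$, so $y'_ij_w=\ell_{w,i}\,j_w$ for some $\ell_{w,i}\in\mathbb{F}[y]$. The $\ell_{w,i}$ are also the diagonal entries of $y_i'$ in the original basis. They therefore lie in $R[y]$ and have degree $t$, so they are linear forms in $y$ with real coefficients.

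To determine them, define a derivation $\epsilon$ of the algebra $\bigoplus\Hom(B_u,B_{u'})\otimes\Hom(B_w,B_{w'})$ by
\[\epsilon(f\otimes g)=k\,f\otimes g\quad\text{if }\deg(f)=q^k.\]
Apply it to the matrix entries of~\eqref{eq:curv}. We obtain
\[\delta\,\epsilon(\delta)+\epsilon(\delta)\,\delta=\sum_ix_iy_i-\sum_ix_i'y_i'.\]
So the right-hand side acts as zero on $M[y]$. This gives
\[\sum_iw(x_i)\,\ell_{w,i}=\sum_ix_iy_i=\sum_iw(x_i)\,w(y_i).\]
The $w(x_i)$ are linearly independent over $\R[y]$, so $\ell_{w,i}=w(y_i)$.
\end{proof}

\subsection{Lifting alternating polynomials}

\begin{lemma}\label{lem:gamma}
There are degree zero chain maps $\one\xrightarrow{\Psi}\FT^{-1}\xrightarrow{\gamma}\bZ$ such that
\[\ev\circ f(x')\circ\gamma\circ\Psi=\Alt(f)\qquad\text{for all }f\in R.\]
\end{lemma}
\begin{proof}
Write $B_0=B_{w_0}=Q^{-N}R\otimes_{R^W}R$, and let $\pi$ be the product of the positive roots. The extension $R^W\subset R$ is Frobenius with trace $\partial=\pi^{-1}\Alt$, and dual bases satisfy $\sum_ke_ke_k^*=\pi$. Consider the degree zero maps
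\[\one\xrightarrow{\ \iota\ }Q^{-N}B_0\xrightarrow{\ \sigma\ }B_0B_0\xrightarrow{\ \cap\ }\one\]
given by
\[\iota(1)=\sum_ke_k\otimes e_k^*,\qquad \sigma(g\otimes h)=g\otimes1\otimes h,\qquad \cap(g\otimes f\otimes h)=g\,\partial(f)\,h.\]
Write $\cap=\ev\circ\bm(\varphi)$ with $\varphi:B_0\boxtimes B_0\to\bD^0$, and put $\rho=\bm(\varphi)\circ\sigma:Q^{-N}B_0\to\bZ$. Then
\[\ev\circ f(x')\circ\rho\circ\iota=\pi\,\partial(f)=\Alt(f).\]
It remains to factor $\rho$ through $\FT^{-1}$.

By (R3), $H^\bullet\Hom(B_0,\FT^{-1})\cong\Hom(Q^{2N}B_0,\one)$. This is free of rank one over $R$, generated by a map $p:Q^{-N}B_0\to\FT^{-1}$. The degree zero term of $\FT^{-1}$ is $B_0B_0$, which is a sum of shifts of $B_0$. So for every $B\in\SBim$ the map
\[p_*:\Hom(B,Q^{-N}B_0)\to H^0\Hom(B,\FT^{-1})\]
is surjective.

Let $U=\mathbb{F}\otimes_{R\otimes R}\Hom(B,Q^{-N}B_0)$, where $R\otimes R$ acts on $\mathbb{F}$ through multiplication. After localization, $B$ splits into standard bimodules $\mathbb{F}_w$; let $m$ be the multiplicity of $\mathbb{F}_e$. The localization of $B_0$ is $\bigoplus_w\mathbb{F}_w$, and that of $\FT^{-1}$ is equivalent to $\mathbb{F}_e$. So $U$ and $\mathbb{F}\otimes_RH^0\Hom(B,\FT^{-1})$ both have dimension $m$. The surjection between them induced by $p_*$ is thus an isomorphism. Hence $\ker p_*$ maps to zero in $U$.

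The module $H^0\Hom(B,\bZ)$ is torsion-free by Lemma~\ref{lem:Z}(1). Its left and right $R$-actions agree, because $\bZ$ has a $y$-ification. It follows that $\rho_*$ kills $\ker p_*$. Since $\FT^{-1}$ and $\bZ$ are resolutions, $\rho$ is homotopic to $\gamma\circ p$ for some $\gamma$. Take $\Psi=p\circ\iota$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:alt}]
Extend $\Psi$ and $\gamma$ to closed elements of $\Hom_y$ by Lemma~\ref{lem:yify}, keeping the same names. Expand $\gamma\Psi$ in the basis $j_w$ and apply $\ev$. By Lemma~\ref{lem:Z}(2) there are $r_w\in\mathbb{F}$ such that
\[\ev\circ G(x',y')\circ\gamma\circ\Psi=\sum_wr_w\,wG\]
for all $G$. Taking $G\in R$ and using Lemma~\ref{lem:gamma} gives $r_w=\sgn(w)$, by the linear independence of field automorphisms. Hence
\begin{equation}\label{eq:alt}
\ev\circ G(x',y')\circ\gamma\circ\Psi=\Alt(G)\qquad\text{for all }G\in\R[x,y].
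\end{equation}
For alternating $G$, take $\beta=|W|^{-1}\ev\circ G(x',y')\circ\gamma$.
\end{proof}

\subsection{Existence of the eigenmaps}

We need a test for when a polynomial acts nontrivially on a cell.

\begin{lemma}\label{lem:circle}
Let $z\in\lambda$, and let $f\in R$ have degree $q^a$. If $fB_z=0$ in $\cS_\lambda$, then $C_{z^{-1}}f=0$.
\end{lemma}
\begin{proof}
For $X\in\SBim$, let $\tr_X(f)\in R$ be the composite
\[\one\to X^\vee X\xrightarrow{X^\vee fX}X^\vee X\to\one\]
given by the pivotal structure. The operator $\tr_X$ is additive in $X$ and unchanged by shifts. It satisfies $\tr_{XY}=\tr_Y\circ\tr_X$ and $\tr_{B_s}(f)=f-s(f)$. Therefore $\tr_{B_z}(f)=C_{z^{-1}}f$.

Decompose $B_{z^{-1}}B_z$ into summands $Q^kB_u$. By (C2), a nonzero degree zero map $\one\to Q^kB_u$ requires $k\leq-\ba(u)$. By (C3), this forces $k=-a$ and $u\in\lambda$. Likewise the map to $\one$ is nonzero only on summands $Q^aB_{u'}$ with $u'\in\lambda$. So $\tr_{B_z}(f)$ depends only on the components $Q^{-a}B_u\to Q^aB_{u'}$ of $B_{z^{-1}}fB_z$. As $f$ has degree $Q^{2a}$, these are degree zero maps $B_u\to B_{u'}$, hence scalars. They vanish if $fB_z$ vanishes in $\cS_\lambda$.
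\end{proof}

\begin{proposition}\label{prop:exist}
There are $\lambda$-equivalences $\alpha_\lambda$, one for each non-exceptional cell, such that $\alpha_\lambda$ is not a $\mu$-equivalence for any other non-exceptional cell $\mu$.
\end{proposition}
\begin{proof}
By (C5), $E_\lambda$ occurs in degree $a$ of $\R[x]$, and $E_\lambda\otimes\sgn$ occurs in degree $a'$ of $\R[y]$. Real representations are self-dual. So there is an alternating polynomial
\[G^\lambda=\sum_{|I|=a'}G^\lambda_I(x)\,y^I\]
of degree $\Sigma_\lambda$ whose coefficients $G_I^\lambda$ span the copy of $E_\lambda$. Let $\beta^\lambda=\sum_J\beta^\lambda_Jy^J$ and $\Psi=\sum_I\Psi_Iy^I$ be as in Proposition~\ref{prop:alt}. The constant term $\beta^\lambda_0$ is a chain map $\Sigma_\lambda\FT^{-1}\to\one$. Tensoring it with $\FT$ gives a chain map $\alpha_\lambda:\Sigma_\lambda\to\FT$.

The coefficient $\beta_J^\lambda$ is a map out of the term of $\FT^{-1}$ in degree $2|J|-2a'$. By Proposition~\ref{prop:half}(1), it vanishes in $\cS_\lambda$ when $J\neq0$. For $|I|=a'$, the map $\Psi_I$ lands in degree $-2a'$, so for the same reason it is a chain map over $\cS_\lambda$. Comparing coefficients in $\beta^\lambda\circ\Psi=G^\lambda$ gives
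\begin{equation}\label{eq:factor}
G_I^\lambda=\beta_0^\lambda\circ\Psi_I\qquad\text{in }\K^b(\cS_\lambda).
\end{equation}
Since $E_\lambda$ belongs to $\lambda$, we can choose $z\in\lambda$ and $I$ with $C_{z^{-1}}G^\lambda_I\neq0$. By Lemma~\ref{lem:circle}, $G_I^\lambda B_z\neq0$ in $\cS_\lambda$. By~\eqref{eq:factor}, $\beta_0^\lambda B_z\neq0$ in $\K^b(\cS_\lambda)$. Lemma~\ref{lem:conj} now shows that $\alpha_\lambda$ is a $\lambda$-equivalence.

Finally, let $\mu\neq\lambda$ be non-exceptional with $\Sigma_\mu=\Sigma_\lambda$. The argument above also gives $G^\mu_I=\beta^\mu_0\circ\Psi_I$ in $\K^b(\cS_\lambda)$. In that category $\beta_0^\mu B_z=r\,\beta_0^\lambda B_z$ for some scalar $r$, so $(G_I^\mu-rG_I^\lambda)B_z=0$. By Lemma~\ref{lem:circle},
\[C_{z^{-1}}G_I^\mu=r\,C_{z^{-1}}G_I^\lambda.\]
The two sides lie in non-isomorphic irreducible subrepresentations of $R$, so $r=0$. Thus $\alpha_\mu$ is not a $\lambda$-equivalence.
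\end{proof}

\subsection{Constructing the $\bP_\lambda$}

The next lemma shows that $\lambda$-equivalences are needed for any diagonalization.

\begin{lemma}\label{lem:necessary}
Let $\alpha_i:\Sigma_i\to\FT$ be maps from scalar objects with
\[\Cone(\alpha_1)\cdots\Cone(\alpha_r)\simeq0.\]
Then for every cell $\lambda$, some $\alpha_i$ is a $\lambda$-equivalence.
\end{lemma}
\begin{proof}
Fix $z\in\lambda$ and work in $\K^b(\cS_\lambda)$. There is an $i$ such that $X=\Cone(\alpha_{i+1})\cdots\Cone(\alpha_r)B_z$ is nonzero and $\alpha_iX$ is invertible. By Proposition~\ref{prop:half}(2), $X$ is a finite iterated extension of shifts of $B_z$. So $M=H^\bullet\Hom(B_z,X)$ is nonzero. The same proposition gives
\[\Sigma_iM\cong H^\bullet\Hom(B_z,\FT X)\cong\Sigma_\lambda M.\]
The Poincar\'e series of $M$ lies in the domain $\mathbb{Z}((Q))[T^{\pm1}]$, so $\Sigma_i\cong\Sigma_\lambda$.

The objects $Y$ with $\alpha_i^{\otimes m}Y=0$ for some $m$ are closed under shifts and cones. The object $X$ is not among them, since every $\alpha_i^{\otimes m}X$ is invertible. Hence $\alpha_iB_z\neq0$, and Lemma~\ref{lem:conj} applies.
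\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:diag}]
(1)$\Rightarrow$(2). We use the idempotents attached to cell ideals, as in~\cite{Hog20}, and recall their construction. List the cells as $\lambda_1,\dots,\lambda_r$, so that $\lambda_i<\lambda_j$ implies $i<j$. Let $\mathcal{J}_i\subset\SBim$ be the two-sided tensor ideal spanned by the first $i$ cells.

Resolve the restriction of the module $\Hom(-,\one)$ to $\mathcal{J}_i$. This gives a complex $\mathbf{E}_i\in\Ch^-(\mathcal{J}_i)$ and a map $\mathbf{E}_i\to\one$. Its cone $\mathbf{A}_i$ has the property that $\Hom(B,\mathbf{A}_i)$ is acyclic for all $B\in\mathcal{J}_i$. The ideal $\mathcal{J}_i$ is closed under duals, so adjunction gives $B\mathbf{A}_i\simeq0\simeq\mathbf{A}_iB$ for $B\in\mathcal{J}_i$. Hence $\mathbf{A}_i$ kills $\Ch^-(\mathcal{J}_i)$ on both sides. It follows that
\[X\mathbf{E}_i\simeq\mathbf{E}_iX\mathbf{E}_i\simeq\mathbf{E}_iX,\qquad X\mathbf{A}_i\simeq\mathbf{A}_iX\mathbf{A}_i\simeq\mathbf{A}_iX\]
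for every $X\in\Ch^-(\SBim)$. For $i\leq j$ we also have
\[\mathbf{E}_i\mathbf{A}_j\simeq0,\qquad\mathbf{E}_i\mathbf{E}_j\simeq\mathbf{E}_i,\qquad\mathbf{A}_i\mathbf{A}_j\simeq\mathbf{A}_j.\]

Put $\bP_{\lambda_i}=\mathbf{E}_i\mathbf{A}_{i-1}$. These are orthogonal idempotents that commute with every complex. They are nonzero, because $\bP_\lambda B_z\simeq B_z$ over $\cS_\lambda$ for $z\in\lambda$. The triangles $\mathbf{E}_{i-1}\to\mathbf{E}_i\to\bP_{\lambda_i}$ express $\one\simeq\mathbf{E}_r$ as a one-sided twist of their sum. Also $\bP_{\{e\}}\simeq\mathbf{A}_{r-1}\simeq\bP_W$ by Theorem~\ref{thm:P}.

By (1) and (C5), no cell is exceptional, so Proposition~\ref{prop:exist} provides all the $\alpha_\lambda$. For $B\in\mathcal{J}_i$, the complex $\Cone(\alpha_{\lambda_i})B$ is equivalent to a complex over $\mathcal{J}_{i-1}$. Thus $\Cone(\alpha_{\lambda_i})B\mathbf{A}_{i-1}\simeq0$. Applying this to the terms of the bounded above complex $\mathbf{E}_i$ gives $\Cone(\alpha_{\lambda_i})\bP_{\lambda_i}\simeq0$. The product in the other order vanishes because the factors commute.

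(2)$\Rightarrow$(3). Since $\FT\bP_i\simeq\Sigma_i\bP_i$, every $\Cone(\alpha_j)$ preserves the triangulated category generated by the shifts of $\bP_i$. The cone of $\alpha_i$ kills this category. So the product of all the cones, in any order, kills each $\bP_i$, and hence kills $\one$.

(3)$\Rightarrow$(1). By Lemma~\ref{lem:necessary}, every cell admits a $\lambda$-equivalence. Proposition~\ref{prop:nonexist} below, whose proof does not use this theorem, shows that no cell is exceptional. By (C5), this is (1).

Finally, Lemma~\ref{lem:necessary} and Proposition~\ref{prop:exist} show that no factor of $\bigotimes_\lambda\Cone(\alpha_\lambda)$ can be omitted.
\end{proof}

\section{The ring structure of $H^\bullet\End(\bP_W)$}

The complex $\bZ$ also determines the endomorphisms of the symmetrizer. Here no type is excluded.

\begin{thm}\label{thm:ring}
Let $W$ be any finite Coxeter group, with degrees $d_1,\dots,d_n$. Let $u_i$ be variables of degree $qt^{1-d_i}$. There is a bounded complex $K$ such that $\bP_W$ is homotopy equivalent to an $\R[u]$-linear twist of $K\otimes\R[u_1,\dots,u_n]$. For this model of $\bP_W$, the map
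\[\R[u_1,\dots,u_n]\longrightarrow\End(\bP_W)\]
is a quasi-isomorphism of $dg$-algebras.
\end{thm}

\begin{remark}
In type $\mathbb{B}_n$ we have $d_i=2i$, which gives the degrees in~\cite[Theorem 4.1]{Cat}. That theorem is stated over $\mathbb{Q}$. It follows from ours, because $\Hom$ complexes commute with extension of scalars, and a connected graded $\mathbb{Q}$-algebra that becomes polynomial over $\R$ is polynomial.
\end{remark}

The quotient $\cS_{\{e\}}$ is the category of graded vector spaces. Let $\Phi:\SBim\to\cS_{\{e\}}$ be the quotient functor, and put
\[K=(\id\boxtimes\Phi)(\bD)\in\Ch^b(\SBim).\]
Fix $X\in\SBim$ and apply $\Hom(X,-)$ to the first factor of $\bD$. The result is a resolution of the projective module $\Hom(-,X^\vee)$, so it is homotopy equivalent to $X^\vee$. Hence $\Hom(X,K)\simeq\Phi(X^\vee)$. In other words, $K$ resolves the one-dimensional module $\Phi(-)^*$.

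\begin{lemma}\label{lem:exterior}
The $dg$-algebra $\End(K)$ is quasi-isomorphic to the exterior algebra $\Lambda=\Lambda[\theta_1,\dots,\theta_n]$ with zero differential, where $\deg(\theta_i)=T^{-1}t^{d_i}$.
\end{lemma}
\begin{proof}
The image of $\delta|_{y=0}$ is an element $\delta_K\in\End(K)[y']$ whose square $-\sum_ix_i'y_i'$ is central. So $\mathcal{B}=(\End(K)[y'],[\delta_K,-])$ is a $dg$-algebra over $\R[y']$, with $\mathcal{B}/(y')=\End(K)$. We first show that
\begin{equation}\label{eq:coinv}
H^\bullet(\mathcal{B})\cong\mathcal{C}:=\R[y']/(p_1,\dots,p_n)
\end{equation}
as $\R[y']$-algebras, where the $p_i$ are basic invariants. As an abstract ring isomorphism this is an instance of Koszul duality~\cite{BGS,Mak}, but we need the action of $y'$.

Since $\Phi$ is monoidal, $\Phi(K)=\Phi(\bm(\bD))$. The augmentation of $K$ therefore gives an $\R[y']$-linear quasi-isomorphism
\[\mathcal{B}\longrightarrow\Phi(K)^*[y']=\Phi(\bZ)^*.\]
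We have $\Phi(\nabla_w\nabla_{w^{-1}})\simeq t^{-\ell(w)}\R$. By Lemma~\ref{lem:Z}(1), $H^\bullet(\mathcal{B})$ has Poincar\'e polynomial $\sum_wt^{\ell(w)}$.

Let $\mathcal{N}$ be the cohomology of $\Phi(\bZ)^*[y]$, with the differential given by the $y$-ification. Since $H^\bullet(\mathcal{B})$ lies in even degrees, $\mathcal{N}$ is free over $\R[y]$ and $\mathcal{N}/(y)=H^\bullet(\mathcal{B})$.

Suppose $G(y,y')$ kills the class $\Phi(\ev)\in\mathcal{N}$. Compose with $G'(y')\gamma\Psi$ for an arbitrary polynomial $G'$, and use~\eqref{eq:alt}. We get
\[\sum_w\sgn(w)\,G(y,wy)\,G'(wy)=0.\]
By independence of characters, $G(y,wy)=0$ for all $w$. So the submodule $\R[y,y']\,\Phi(\ev)$ surjects onto the coordinate ring of the union of the graphs $y'=wy$. This ring is $\R[y]\otimes_{\R[y]^W}\R[y']$. Its Hilbert series is $(1-t)^{-n}\sum_wt^{\ell(w)}$, which is also that of $\mathcal{N}$. Hence $\mathcal{N}$ is isomorphic to this ring as an $\R[y,y']$-module. Reducing modulo $y$ proves~\eqref{eq:coinv}.

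Now give an element of degree $T^iQ^j$ the weight $i+j$. The differential has weight one, while $y'$ and $\mathcal{C}$ have weight zero. Let $\mathcal{B}'\subset\mathcal{B}$ be spanned by the elements of negative weight and the cocycles of weight zero. Then $\mathcal{B}\leftarrow\mathcal{B}'\to\mathcal{C}$ are quasi-isomorphisms of $dg$-algebras over $\R[y']$. Tensor them over $\R[y']$ with the Koszul algebra resolving $\R$. This shows that $\End(K)$ is quasi-isomorphic to $\mathcal{C}\otimes^L_{\R[y']}\R$ as a $dg$-algebra. Finally, $\mathcal{C}$ is resolved by $\R[y']\otimes\Lambda$ with $d\theta_i=p_i$, so this derived tensor product is $\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ring}]
The element $\omega=\sum_i\theta_iu_i\in\Lambda\otimes\R[u]$ has degree $T$ and square zero. Lemma~\ref{lem:exterior} gives a bigraded $A_\infty$-quasi-isomorphism $\Lambda\to\End(K)$. It carries $\omega$ to a Maurer--Cartan element
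\[\tilde\omega=\sum_i\tilde\theta_iu_i+(\text{terms of higher order in }u)\in\End(K)\otimes\R[u],\]
where $\tilde\theta_i$ is a cocycle representing $\theta_i$. The sum is finite, because $K$ is bounded and each $u_i$ has cohomological degree $2-2d_i<0$. Define
\[P=(K\otimes\R[u],\ d_K+\tilde\omega)\in\Ch^-(\SBim).\]
The filtration of $P$ by powers of $u$ is finite in each cohomological degree. We use it to compute three $\Hom$ complexes.

First, $\Hom(B_w,P)$ is acyclic for $w\neq e$, since $\Hom(B_w,K)$ is. By adjunction, $B_sP\simeq0\simeq PB_s$ for all $s\in S$.

Second, the spectral sequence for $\Hom(\one,P)$ has first page $\R[u]$, which lies in even degrees. So $H^\bullet\Hom(\one,P)$ is free of rank one over $\R[u]$. It is generated by a map $\eta:\one\to P$ that lifts the generator of $H^\bullet\Hom(\one,K)=\R$.

Third, the spectral sequence for $\Hom(P,K)$ has first page $\Lambda\otimes\R[u]^*$ with the Koszul differential. So $H^\bullet\Hom(P,K)$ is one-dimensional, spanned by the projection $P\to K$.

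It follows that $\eta^*:\Hom(P,K)\to\Hom(\one,K)$ is a quasi-isomorphism. Hence $\Phi(\Cone(\eta))^*\simeq\Hom(\Cone(\eta),K)$ is acyclic, and the minimal complex of $\Cone(\eta)$ contains no shift of $\one$. By Theorem~\ref{thm:P}, $P\simeq\bP_W$.

By the first computation, $\Hom(\Cone(\eta),P)$ is also acyclic. So in the sequence
\[\R[u]\longrightarrow\End(P)\xrightarrow{\ \eta^*\ }\Hom(\one,P)\]
the second map is a quasi-isomorphism. The composite is a quasi-isomorphism by the second computation. Therefore so is the first map.
\end{proof}

\section{The half twist in types $\mathbb{E}_7$, $\mathbb{E}_8$, $\mathbb{H}_3$ and $\mathbb{H}_4$}\label{sec:exceptional}

The obstruction in these four types is a sign. It comes from conjugation by the half twist, for the action defined in Section~\ref{ssec:conj}. The conjugation functor itself is studied in~\cite{EH3}; we prove the small part that we need.

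\begin{lemma}\label{lem:sign}
Suppose $w_0$ acts as $-1$ on the geometric representation. Then the half twist acts on $H_\lambda$ as the scalar $(-1)^{a+a'+N}$.
\end{lemma}
\begin{proof}
Let $\Gamma(X)=\HT X\,\HT^{-1}$. The half twist is central in the braid group, so $\Gamma(\Delta_s)\simeq\Delta_s$. Thus $\Gamma$ takes $\kappa:t^{1/2}\one\to\Delta_s$ to a nonzero multiple of itself. Since $\Cone(\kappa)\simeq B_s$, we get $\Gamma(B_s)\simeq B_s$. So for every $X\in\SBim$, the complex $\Gamma(X)$ is homotopy equivalent to a bimodule in degree zero.

As a complex of bimodules, $\HT$ is quasi-isomorphic to the standard bimodule $Q^NR_{w_0}$. So $H^0\Gamma(X)$ is naturally isomorphic to the bimodule $X^-$ obtained from $X$ by twisting both actions by $x_i\mapsto-x_i$. The truncation maps
\[\Gamma(X)\longleftarrow\tau_{\leq0}\Gamma(X)\longrightarrow X^-\]
are therefore homotopy equivalences of complexes of bimodules, and they are strictly natural in $X$. Totalizing, we get $\Gamma(X)\simeq X^-$ for bounded complexes $X$, naturally for chain maps of all bidegrees.

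Multiplication by $(-1)^{\lfloor k/2\rfloor}$ in bimodule degree $k$ is an isomorphism $X\to X^-$. It commutes with differentials, and it commutes up to the sign $(-1)^m$ with maps of degree $T^jQ^{2m}$. So conjugation by $\HT$ multiplies a map $\one\to\FT$ of degree $T^{2j}Q^{2m}$ by $c\,(-1)^m$, where $c$ is a constant independent of $j$ and $m$. We have $m=-N$ on $H_{\{e\}}$, so our normalization gives $c=(-1)^N$. On $H_\lambda$ we have $m=a-a'$.
\end{proof}

\begin{proposition}\label{prop:nonexist}
An exceptional cell $\lambda$ admits no $\lambda$-equivalence.
\end{proposition}
\begin{proof}
First let $W$ be irreducible, and let $z\in\lambda$. If a $\lambda$-equivalence exists, then $H_\lambda/H_z^\circ$ is a line. By Lemma~\ref{lem:conj}, the braid group acts on it by a character $\chi$. Since $z\neq w_0$, there is an $s$ with $sz>z$, and $\chi(s)=1$ by the same lemma. In the four types at hand, the Coxeter graph is connected with odd labels. So all generators are conjugate in the braid group, and $\chi$ is trivial.

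In these types $w_0=-1$, and the table in (C5) shows that $a+a'+N$ is odd. By Lemma~\ref{lem:sign}, $\chi$ takes the value $-1$ on the half twist. This is a contradiction.

Now let $W=W_1\times W_2$ and $\lambda=\lambda_1\times\lambda_2$, with $W_1$ irreducible and $\lambda_1$ exceptional. By the K\"unneth formula, $H_\lambda$ is spanned by products $\alpha_1\boxtimes\alpha_2$ of homogeneous maps. By Proposition~\ref{prop:half}(2), such a product acts on $B_{z_1}\boxtimes B_{z_2}$ as a tensor product of endomorphisms of $B_{z_1}$ and $B_{z_2}$ whose degrees sum to zero. It can be nonzero only if both degrees are zero. In that case $\alpha_1\in H_{\lambda_1}$, and it acts as zero by the irreducible case.
\end{proof}

Propositions~\ref{prop:exist} and~\ref{prop:nonexist} together prove Theorem~\ref{thm:eigenmaps}, and the proof of Theorem~\ref{thm:diag} is now complete.

\section{Further work}

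The sign in Lemma~\ref{lem:sign} does not obstruct eigenmaps $\Sigma_\lambda^2\to\FT^2$. We do not know whether $\FT^2$ is diagonalizable in types $\mathbb{E}_7$, $\mathbb{E}_8$, $\mathbb{H}_3$ and $\mathbb{H}_4$. Our arguments also do not determine $H^\bullet\Hom(\one,\FT)$ outside type $\mathbb{A}$. It is natural to ask whether it always lies in even cohomological degrees.

\end{document}
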